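\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Eig}{Eig}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bV}{\bar V}
\newcommand{\tG}{\widetilde G}
\numberwithin{equation}{section}

\title{Anderson--Bernoulli localization at large disorder\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$, $d\ge2$, with a potential that takes the values $0$ and $\bV$, where $\bV$ is large. When the sites with potential $0$ are subcritical for percolation, we prove exponential and strong dynamical localization in the lower band outside finitely many intervals of length $O(1/\bV)$. For compactly supported single-site laws with small atoms, we prove localization in the entire spectrum. Both results come from a Wegner estimate that holds for arbitrary nondegenerate bounded laws and uses no unique continuation theorem.
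\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $d\ge2$ and let $\{V(x):x\in\Z^d\}$ be bounded i.i.d.\ real random variables. We consider
\[
H=-\Delta+V,\qquad \Delta u(x)=-2d\,u(x)+\sum_{y\sim x}u(y).
\]
In the Anderson--Bernoulli model, $\Prob[V(x)=0]=p$ and $\Prob[V(x)=\bV]=1-p$, where $p\in(0,1)$ and $\bV>0$. Its almost sure spectrum is $[0,4d]\cup[\bV,\bV+4d]$. Let $p_c=p_c(d)$ be the site percolation threshold of $\Z^d$.

\begin{defn}\label{def:loc}
We say that $H$ is \emph{localized} in a Borel set $I\subset\R$ if both of the following hold.
\begin{enumerate}
\item Almost surely, every polynomially bounded solution of $Hu=Eu$ with $E\in I$ decays exponentially.
\item There are $C,\zeta>0$ such that for all $x,y\in\Z^d$, with the supremum taken over Borel functions,
\[
\mathbb E\sup_{|f|\le1}\big|\langle \one_x,(f\one_I)(H)\one_y\rangle\big|\le C\exp(-|x-y|^\zeta).
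\]
\end{enumerate}
\end{defn}
The first property implies pure point spectrum in $I$ (see \cite[Section 7]{Kirsch}). The second is strong dynamical localization. Both pass to Borel subsets and to finite unions.

\begin{theorem}[Main theorem]\label{thm:main}
Let $d\ge2$ and $0<p<p_c$. There are energies $\lambda^{(1)},\dots,\lambda^{(n)}\in[0,4d]$, depending only on $d$ and $p$, such that for all large $\bV$ the Anderson--Bernoulli operator is localized in $[0,4d]\setminus Y_{\bV}$, where
\[
Y_{\bV}=\bigcup_{i=1}^n\Big[\lambda^{(i)}-\frac{4d^2+1}{\bV},\ \lambda^{(i)}+\frac1{\bV}\Big].
\]
If $1-p_c<p<1$, then for all large $\bV$ it is localized in the image under $E\mapsto\bV+4d-E$ of the corresponding set for the parameter $1-p$.
\end{theorem}

\begin{rem}
The closest earlier result is due to Li \cite{Li}. It gives the first property of Definition \ref{def:loc} for $d=2$ and $1-p_c<p<p_c$, outside intervals of radius $\bV^{-1/4}$. Theorem \ref{thm:main} holds in every dimension, treats each band under its own percolation condition, includes dynamical localization, and shortens the intervals to $O(1/\bV)$. As in \cite{Li}, the $\lambda^{(i)}$ are Dirichlet eigenvalues of finite clusters. To first order in $1/\bV$, tunnelling between clusters lowers these eigenvalues by amounts in $[0,4d^2/\bV]$, which accounts for the shape of $Y_{\bV}$.
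\end{rem}

\begin{rem}
We do not prove localization inside $Y_{\bV}$, which is conjectured in \cite{Li} for $d=2$. Nor do we treat the lower band when $p\ge p_c$. Theorem \ref{thm:criterion} below reduces both questions to an estimate at a single scale, but we have not been able to verify that estimate in these cases.
\end{rem}

For general laws, exceptional intervals come only from heavy atoms.

\begin{theorem}\label{thm:general}
For each $d\ge2$ there is $\delta>0$ with the following property. Let $V=\bV\omega$, where the $\omega(x)$ are i.i.d.\ with a compactly supported law $\mu$ whose atoms all have mass less than $p_c$. Let $a_1,\dots,a_m$ be the atoms of mass at least $\delta$. There are $\lambda^{(1)},\dots,\lambda^{(n)}\in[0,4d]$ such that for all large $\bV$, $H$ is localized in
\[
\big\{E\in\sigma(H):\ |E-\bV a_k-\lambda^{(i)}|\ge2\bV^{-1/2}\text{ for all }k,i\big\}.
\]
In particular, if $m=0$ (for instance, if $\mu$ has no atoms), then $H$ is localized in its entire spectrum.
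\end{theorem}

Localization at large disorder was proved for laws with a bounded density by Fr\"ohlich, Martinelli, Scoppola and Spencer \cite{FS,FMSS}, and for H\"older continuous laws by Carmona, Klein and Martinelli \cite{CKM}. Imbrie \cite{Imbrie} treated a discrete law with $N$ values, for $N$ large. Theorem \ref{thm:general} asks for no modulus of continuity and no particular arrangement of the atoms.

Apart from \cite{Li}, the known results for the Bernoulli model in dimension $d\ge2$ concern spectral edges. Bourgain and Kenig \cite{BK} treated the continuum. On the lattice, Ding and Smart \cite{DS} treated $d=2$, Li and Zhang \cite{LZ} treated $d=3$, and Li, Liu and Zhang \cite{LLZ} recently treated every $d$. These proofs, like that of \cite{Li}, combine a quantitative unique continuation theorem with a Sperner lemma. A recent preprint of OpenAI \cite{OAI} asserts pure point spectrum on $\Z^2$ at every disorder for the uniform law. It uses the density of that law and does not cover Bernoulli potentials.

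We deduce both theorems from a finite-volume criterion. An \emph{$\ell$-cube} is a product of $d$ intervals of $\ell$ integers each. An $\ell$-cube $Q$ is \emph{$(\gamma,E)$-good} if $E\notin\sigma(H_Q)$ and
\[
|(H_Q-E)^{-1}(x,y)|\le\exp\big(\gamma(\sqrt\ell-|x-y|)\big)\quad\text{for all }x,y\in Q.
\]
Otherwise it is \emph{$(\gamma,E)$-bad}. Throughout, $\alpha=4d+24$ and $A=d\alpha^2+1$.

\begin{theorem}\label{thm:criterion}
For $\rho\in(0,1)$ there is $\ell_*=\ell_*(d,\rho)$ with the following property. Let $V$ be i.i.d., let $I$ be a bounded open interval, and let $M$ satisfy
\begin{equation}\label{eq:M}
|V(0)|+\sup_{E\in I}|E|+4d+2\le M\ \text{ a.s.},\qquad
\inf_{z\in\R}\Prob\big[|V(0)-z|\ge M^{-1}\big]\ge\rho .
\end{equation}
Suppose that for some integer $\ell\ge\ell_*$, some $\gamma>0$ and an $\ell$-cube $Q$,
\begin{equation}\label{eq:hyp}
\gamma\sqrt\ell\ge\log M+A\log\ell,\qquad
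\sup_{E\in I}\Prob[Q\text{ is $(\gamma,E)$-bad}]\le\ell^{-A}.
\end{equation}
Then $H$ is localized in every compact subset of $I$.
\end{theorem}

The interval $I$ may lie anywhere in the spectrum. It is important for us that $\ell_*$ does not depend on $M$.

\subsection{Outline}
The initial scale uses subcritical percolation, an idea taken from \cite{Li}. The main task is the Wegner estimate: in a large cube whose bad subcubes lie in a small set $D$, an eigenvalue is unlikely to be extremely close to $E$.

We reveal the potential in layers around $D$ and count the resonances that survive. This strategy, together with the elementary cone property as a source of lower bounds, comes from Imbrie \cite{Imbrie} and from the martingale argument of Liu, Shi and Zhang \cite{LSZ} for a hierarchical model. Those arguments work on geometrically growing scales. They have only logarithmically many steps, and they rely on extra assumptions on the model.

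The new idea is to measure a resonance \emph{relative to its own boundary values} on the region revealed so far. On this scale, one site in the next layer moves the resonance by far more than everything beyond that layer can, however small the boundary values are. So the layers can have a fixed thickness, and polynomially many of them are available. One influential site per layer then suffices. To handle many resonances at once, we compare two quadratic forms on $\R^D$: a Schur complement $F_j$, and a form $N_j$ that measures boundary values. The number of small eigenvalues of $F_j$ relative to $N_j$ never increases, and at each step it drops with a definite probability.

\subsection{Notations}
We write $|x|=\|x\|_\infty$ for $x\in\Z^d$, and $x\sim y$ for nearest neighbours. A \emph{box} is a product of integer intervals. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm or the corresponding operator norm, and $^\top$ denotes the transpose. For finite $S\subset\Z^d$, $H_S$ is the Dirichlet restriction of $H$ and $G_S(E)=(H_S-E)^{-1}$, with $\|G_S(E)\|=\infty$ if $E\in\sigma(H_S)$. Functions are extended by zero when needed. For a symmetric matrix $F$ we put $F[v]=\langle v,Fv\rangle$.

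\subsection*{Organization of remaining text}
Section \ref{sec:initial} verifies \eqref{eq:hyp} and deduces Theorems \ref{thm:main} and \ref{thm:general} from Theorem \ref{thm:criterion}. Section \ref{sec:wegner} proves the Wegner estimate. Section \ref{sec:larger} carries out the multi-scale analysis and proves Theorem \ref{thm:criterion}.

\section{Initial scale}\label{sec:initial}
\subsection{Site percolation}
We use the exponential decay of the subcritical cluster size (see \cite{AV} for site percolation). For $p<p_c$ there is $c_0>0$ such that, for all $s\ge1$, the open cluster of the origin has at least $s$ sites with probability at most $e^{-c_0s}$. Put $s(\ell)=\lceil c_0^{-1}(A+d+1)\log\ell\rceil$. Then
\begin{equation}\label{eq:perc}
\Prob[\text{an open cluster meeting a given $\ell$-cube has more than $s(\ell)$ sites}]\le\ell^{-A-1}.
\end{equation}
Let $\Eig_s\subset[0,4d]$ be the finite set of all eigenvalues of $(-\Delta)_S$, where $S$ ranges over connected sets with at most $s$ sites.

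\begin{lemma}\label{lem:alg}
Fix $s_0$ and $\lambda\in\Eig_{s_0}$. There is $C$ such that $|\lambda'-\lambda|\ge e^{-Cs}$ for all $s\ge1$ and $\lambda'\in\Eig_s\setminus\{\lambda\}$.
\end{lemma}
\begin{proof}
Let $P\in\Z[X]$ be the minimal polynomial of $\lambda$. It has finitely many roots, so we may assume $P(\lambda')\neq0$. Then $P(\lambda')$ is an eigenvalue of a symmetric integer matrix $P((-\Delta)_S)$ of size at most $s$, whose norm is at most a constant $C_1\ge1$. The product of the nonzero eigenvalues of this matrix is a nonzero integer. Hence $C_1^{-s}\le|P(\lambda')|\le C_2|\lambda'-\lambda|$.
\end{proof}

\subsection{Resolvent estimate}
The next lemma is a Combes--Thomas estimate \cite{CT} with a weight that is constant on clusters.

\begin{lemma}\label{lem:CT}
There is $c_1=c_1(d)>0$ such that the following holds for $r>0$ and $\bV$ large in terms of $d$ and $r$. Let $Q$ be a cube and suppose that each component of $O=\{x\in Q:V(x)=0\}$ has at most $s$ sites, where $s\ge1$. Assume one of the following.
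\begin{enumerate}
\item[(a)] $|V|\ge r\bV$ on $Q\setminus O$, $|E|\le2\bV^{1/2}$, $\dist(E,\Eig_s)\ge\bV^{-1/2}$, and $\beta=\frac18\log\bV$.
\item[(b)] $V=\bV$ on $Q\setminus O$, $|E|\le4d+1$, $\dist\big(E,\Eig_s+[-4d^2/\bV,0]\big)\ge1/(2\bV)$, and $\beta=c_1$.
\end{enumerate}
Then $|G_Q(E)(x,y)|\le\bV^3e^{-\beta|x-y|/s}$ for all $x,y\in Q$.
\end{lemma}
\begin{proof}
Fix $y$. Let $\phi(x)$ be the least number of edges not contained in $O$ on a path in $Q$ from $y$ to $x$. Then $\phi$ is constant on the components of $O$ and changes by at most $1$ across an edge. Deleting the counted edges from a self-avoiding optimal path leaves $\phi(x)+1$ pieces with at most $s$ sites each. So $\phi(x)\ge|x-y|/s-1$, and it suffices to show that $X=e^{\beta\phi}(H_Q-E)e^{-\beta\phi}$ satisfies $\|X^{-1}\|\le\bV^2$.

With respect to the decomposition $Q=O\cup(Q\setminus O)$,
\[
X=\begin{pmatrix}(-\Delta)_O-E&-B_1\\-B_2&V+R\end{pmatrix},\qquad \|R\|\le|E|+4de^\beta .
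\]
Let $B$ be the adjacency matrix between $O$ and $Q\setminus O$. Then $\|B\|\le2d$, and both $\|B_1-B\|$ and $\|B_2-B^\top\|$ are at most $2d(e^\beta-1)$. Also $\|(V+R)^{-1}\|=O(1/\bV)$. Consider the Schur complement
\[
Z=(-\Delta)_O-E-B_1(V+R)^{-1}B_2 .
\]
In case (a) the last term is $O(\bV^{-3/4})$, so $\|Z^{-1}\|\le2\bV^{1/2}$.

In case (b), $(V+R)^{-1}=\bV^{-1}+O(\bV^{-2})$. Choose $c_1$ so that
\[
\|B_1B_2-BB^\top\|\le4d^2(e^{2c_1}-1)\le1/8.
\]
Then $Z$ is within $1/(4\bV)$ of $(-\Delta)_O-\bV^{-1}BB^\top-E$. Since $0\le BB^\top\le4d^2$, the min-max principle shows that all eigenvalues of this symmetric matrix have modulus at least $1/(2\bV)$. So $\|Z^{-1}\|\le4\bV$.

In both cases the block inversion formula gives $\|X^{-1}\|=O(\bV)$.
\end{proof}

\subsection{Initial scale analysis}
In this subsection we assume Theorem \ref{thm:criterion}. Let $V=\bV\omega$, where the law $\mu$ of $\omega(x)$ is supported in $[-C_0,C_0]$, $C_0\ge1$, and is not a point mass. For large $\bV$, condition \eqref{eq:M} holds for intervals $I\subset(-2C_0\bV,2C_0\bV)$, with $M=4C_0\bV$ and some $\rho=\rho(\mu)>0$. Note that the first inequality in \eqref{eq:hyp} follows from
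\begin{equation}\label{eq:suff}
\gamma\sqrt\ell\ge3\log\bV,\qquad \ell^A\le\bV .
\end{equation}

\begin{prop}\label{prop:atom}
Let $0<\mu(\{a\})<p_c$. There is $s$ such that, for large $\bV$, $H$ is localized in every compact subset of
\[
U_a=\{E:\ |E-\bV a|<2\bV^{1/2},\ \dist(E-\bV a,\Eig_s)>\bV^{-1/2}\}.
\]
\end{prop}
\begin{proof}
Call $x$ open if $\omega(x)=a$. Fix $\ell\ge\max(\ell_*,2)$ with $\sqrt\ell\ge24s(\ell)$, and put $s=s(\ell)$. Fix $r>0$ with
\[
\ell^d\,\Prob[0<|\omega(0)-a|<r]\le\ell^{-A-1}.
\]
Let $E\in U_a$. By \eqref{eq:perc}, with probability at least $1-\ell^{-A}$, Lemma \ref{lem:CT}(a) applies in an $\ell$-cube to the potential $V-\bV a$ and the energy $E-\bV a$. Put $\gamma=(\log\bV)/(8s)$. Then \eqref{eq:suff} holds, and on that event the cube is $(\gamma,E)$-good. Apply Theorem \ref{thm:criterion} to each of the finitely many intervals that make up $U_a$.
\end{proof}

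\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p<p_c$. Apply Proposition \ref{prop:atom} with $a=0$, and let the $\lambda^{(i)}$ be the elements of the resulting set $\Eig_s$. For $\lambda=\lambda^{(i)}$ put
\[
U^{(i)}=\big(\lambda-2\bV^{-1/2},\lambda+2\bV^{-1/2}\big)\setminus\Big[\lambda-\frac{4d^2+1/2}{\bV},\ \lambda+\frac1{2\bV}\Big].
\]
The open sets $U_0,U^{(1)},\dots,U^{(n)}$ cover the closure of $[0,4d]\setminus Y_{\bV}$. So it remains to verify \eqref{eq:hyp} on each $U^{(i)}$.

Take $\ell=\lceil(\log\bV)^3\rceil$, so that $s(\ell)=O(\log\log\bV)$. By Lemma \ref{lem:alg}, for large $\bV$ every element of $\Eig_{s(\ell)}\setminus\{\lambda\}$ is at distance at least $4\bV^{-1/2}$ from $\lambda$. Hence every $E\in U^{(i)}$ satisfies the gap condition of Lemma \ref{lem:CT}(b), with $s(\ell)$ in place of $s$. With $\gamma=c_1/s(\ell)$, \eqref{eq:suff} holds for large $\bV$. Now \eqref{eq:hyp} follows from \eqref{eq:perc} and Lemma \ref{lem:CT}(b).

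For the upper band we use the symmetry from \cite{Li}. Multiplication by $(-1)^{x_1+\dots+x_d}$ conjugates $H$ to $\bV+4d-H'$, where $H'=-\Delta+\bV-V$ is the model with parameter $1-p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $\rho=1-p_c>0$, $\ell=\max(\ell_*(d,\rho),25)$ and $\delta=\ell^{-A-d}$. Every sufficiently short interval has $\mu$-mass at most $p_c$, and has mass at most $\delta$ unless it contains some $a_k$. Indeed, a sequence of counterexamples would have a subsequence shrinking to a point. The upper limit of their masses is at most the mass of that point, and is $0$ if they omit the point. In particular, \eqref{eq:M} holds with this $\rho$ for large $\bV$.

Suppose $|E|<2C_0\bV$ and $|E-\bV a_k|>\bV^{1/2}$ for all $k$. With probability at least $1-\ell^d\delta=1-\ell^{-A}$, we have $|V-E|>\bV^{1/2}$ throughout an $\ell$-cube $Q$. The Neumann series in the hopping terms then gives $|G_Q(E)(x,y)|\le\bV^{-|x-y|/4}$. So \eqref{eq:hyp} holds on this open set of energies, with $\gamma=\frac14\log\bV$.

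The remaining energies in the statement lie in the sets $U_{a_k}$ of Proposition \ref{prop:atom}, if the $\lambda^{(i)}$ list the union of the corresponding sets $\Eig_s$. The set in the statement is compact, so the theorem follows.
\end{proof}

\section{Wegner estimate}\label{sec:wegner}
In this section we assume \eqref{eq:M} and \eqref{eq:hyp}, fix $E\in I$, and write ``good'' for ``$(\gamma,E)$-good''. We take $\ell$ large in terms of $d$ and $\rho$ only. Let $\Lambda$ be an $L$-cube with $\ell^\alpha\le L\le\ell^{\alpha^2}$, and put
\[
\kappa=e^{2\gamma\sqrt\ell},\qquad K=\ell^2,\qquad \mathcal N=\exp(\gamma\ell^{2d+8}).
\]
By \eqref{eq:hyp}, $\kappa^{1/2}\ge ML^d$.

\subsection{Auxiliary lemmas}
Let $R$ be a box all of whose sides have at least $\ell$ sites, and let $x\in R$. Centre an $\ell$-cube at $x$ as nearly as possible, and slide it into $R$. This gives an $\ell$-cube $Q(x)$ with $x\in Q(x)\subset R$ such that $|z-x|\ge\ell/4$ for every $z\in Q(x)$ with a neighbour in $R\setminus Q(x)$.

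\begin{lemma}\label{lem:GRI}
Let $u:R\to\R$ and $g=(H_R-E)u$. If $Q=Q(x)$ is good, then
\[
|u(x)|\le\kappa\|g\|_{\ell^2(Q)}+\kappa^{-50}\|u\|_\infty .
\]
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:GRI}
u(x)=\big(G_Q(E)g|_Q\big)(x)+\sum_{z\in Q,\ z'\in R\setminus Q,\ z\sim z'}G_Q(E)(x,z)\,u(z').
\end{equation}
Here $\|G_Q(E)\|\le\ell^de^{\gamma\sqrt\ell}\le\kappa$. The sum has at most $2d\ell^{d-1}$ terms, and $2d\ell^{d-1}e^{\gamma(\sqrt\ell-\ell/4)}\le\kappa^{-50}$.
\end{proof}
For a union of pairwise non-adjacent boxes of this kind, we apply the lemma in the component that contains $x$.

A \emph{defect set} is the intersection of $\Lambda$ with the union of the concentric $3\ell$-cubes of $K$ (not necessarily distinct) $\ell$-cubes in $\Lambda$. There are at most $L^{dK}$ defect sets. Let $\mathcal G_D(E)$ be the event that every bad $\ell$-cube in $\Lambda$ is contained in $D$. Let $\mathcal G(E)$ be the union of these events over all defect sets $D$.

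\begin{lemma}\label{lem:defects}
$\Prob[\mathcal G(E)]\ge1-e^{-K}$.
\end{lemma}
\begin{proof}
Every bad cube meets a member of a maximal disjoint family of bad cubes. So if $\mathcal G(E)$ fails, there are $K$ disjoint bad cubes. By independence this has probability at most $(L^d\ell^{-A})^K\le\ell^{-K}$.
\end{proof}

\subsection{Proof of the Wegner estimate}
\begin{prop}[Wegner estimate]\label{prop:wegner}
With probability at least $1-2e^{-K}$, the event $\mathcal G(E)$ holds and $\|G_\Lambda(E)\|\le\mathcal N$.
\end{prop}
\begin{proof}
Fix a deterministic defect set $D$, and put
\[
J=\ell^{2d+3},\qquad W=\ell^{2d+7},\qquad \nu=\kappa^7,\qquad \tau=\nu^5 .
\]
Cut $\Lambda$ perpendicularly to $e_1$ into \emph{layers} of thickness between $2\ell$ and $4\ell$. For $0\le j\le J$, let $S_j$ be the union of the layers that are at most $j$ layers away from a layer meeting $D$. Let $\partial_j$ be the set of sites in $S_j$ with a neighbour in $\Lambda\setminus S_j$. We record three geometric facts.
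\begin{enumerate}
\item[(G1)] The components of $S_j$ are boxes of thickness at most $4\ell K(2J+3)\le W<L$. So each has at least one of its two faces perpendicular to $e_1$ contained in $\partial_j$.
\item[(G2)] Each $x\in\partial_j$ has exactly one neighbour $x^+$ in $\Lambda\setminus S_j$, and $x$ is the only neighbour of $x^+$ in $S_j$.
\item[(G3)] For $j\ge1$, $\dist(\partial_j,S_{j-1})\ge2\ell$. In particular $\dist(\partial_j,D)\ge2\ell$.
\end{enumerate}

We first remove the resonances by an artificial shift on $D$. For $t\in[1,2]$ put $\tG_S=(H_S+t\one_D-E)^{-1}$ and $\tG_j=\tG_{S_j}$. Let $\mathcal T_t$ be the event that $\|\tG_S\|\le\nu$ for all $S\in\{S_1,\dots,S_J,\Lambda\}$.

\begin{cla}\label{cla:shift}
On $\mathcal G_D(E)$, the set of $t\in[1,2]$ for which $\mathcal T_t$ holds has measure at least $1/2$.
\end{cla}
\begin{proof}[Proof of the claim]
Let $u$ be a normalized eigenfunction of $H_S+t\one_D-E$ with eigenvalue in $[-1/\nu,1/\nu]$. Suppose that $\|u\|_{\ell^2(D)}<\kappa^{-2}$. Then $\|(H_S-E)u\|\le3\kappa^{-2}$. For $x\notin D$ the cube $Q(x)$ is good, so Lemma \ref{lem:GRI} gives $|u(x)|\le4/\kappa$. The same bound holds on $D$, and this contradicts $\|u\|=1$.

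Label the eigenvalues analytically in $t$. They are nondecreasing, with derivative $\|u\|_{\ell^2(D)}^2$, which is at least $\kappa^{-4}$ while the eigenvalue is in $[-1/\nu,1/\nu]$. So each eigenvalue lies in this interval for a set of $t$ of measure at most $2\kappa^{-3}$. There are at most $(J+1)L^d\le\kappa^2$ eigenvalues to consider.
\end{proof}

Now fix $t$. For $1\le j\le J$, let $\mathcal A_j$ be the event that $\|\tG_i\|\le\nu$ for $1\le i\le j$ and that every bad $\ell$-cube in $S_j$ is contained in $D$. These events decrease with $j$, and $\mathcal A_j$ depends only on $V|_{S_j}$. Define symmetric matrices on $\R^D$ by
\[
F_S[v]=t^{-1}\|v\|^2-\langle v,\tG_Sv\rangle,\qquad
N_j[v]=\|\tG_jv\|_{\ell^2(\partial_j)}^2+\varepsilon_j\|v\|^2,
\]
where $\varepsilon_j=M^{-2W}\tau^{-2j-4}$. Put $F_j=F_{S_j}$. Given $j$ and $v$, let $f$ be the function with $f(x^+)=(\tG_jv)(x)$ for $x\in\partial_j$, and zero elsewhere. By (G2),
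\[
N_j[v]=\|f\|^2+\varepsilon_j\|v\|^2.
\]

\begin{cla}\label{cla:forms}
Assume $\mathcal A_j$. If $S\in\{S_{j+1},\Lambda\}$ and $\|\tG_S\|\le\nu$, then
\begin{equation}\label{eq:update}
F_S[v]=F_j[v]-\langle f,\tG_Sf\rangle,\qquad\text{and hence}\qquad -\nu N_j\le F_S-F_j\le\nu N_j .
\end{equation}
If $\mathcal A_{j+1}$ holds, then also $N_{j+1}\le\tau^{-2}N_j$.
\end{cla}
\begin{proof}[Proof of the claim]
Let $u=\tG_jv$, extended by zero. Then $(H_S+t\one_D-E)u=v-f$, so $\tG_Sv=u+\tG_Sf$. Since $\langle u,f\rangle=0$,
\[
\langle v,\tG_Sv\rangle=\langle v,u\rangle+\langle\tG_Sv,f\rangle=\langle v,u\rangle+\langle\tG_Sf,f\rangle .
\]
This is \eqref{eq:update}. On $\partial_{j+1}$ we have $\tG_{j+1}v=\tG_{j+1}f$. For $x\in\partial_{j+1}$, by (G3), the cube $Q(x)\subset S_{j+1}$ avoids both $D$ and the support of $f$. So it is good on $\mathcal A_{j+1}$, and Lemma \ref{lem:GRI} gives $|(\tG_{j+1}f)(x)|\le\kappa^{-43}\|f\|$. The last assertion follows because $L^d\kappa^{-86}\le\kappa^{-70}=\tau^{-2}$ and $\varepsilon_{j+1}=\tau^{-2}\varepsilon_j$.
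\end{proof}

On $\mathcal A_j$, let $m_j$ be the number of eigenvalues of $T_j=N_j^{-1/2}F_jN_j^{-1/2}$ in $[-\tau,\tau]$, counted with multiplicity. Call $v$ \emph{resonant at step $j$} if
\[
N_j[v]=1\quad\text{and}\quad F_jv=\theta N_jv\ \text{ for some }|\theta|\le\tau .
\]
This notion depends only on $V|_{S_j}$. A resonant vector exists whenever $m_j>0$.

\begin{cla}\label{cla:count}
On $\mathcal A_{j+1}$ we have $m_{j+1}\le m_j$. If equality holds, then every $v$ that is resonant at step $j$ satisfies $|F_{j+1}[v]|\le19\nu^{-3}$.
\end{cla}
\begin{proof}[Proof of the claim]
Put $T'=N_j^{-1/2}F_{j+1}N_j^{-1/2}$. Let $\theta_k,\theta_k',\theta_k''$ be the increasingly ordered eigenvalues of $T_j,T',T_{j+1}$ respectively. By \eqref{eq:update}, $\|T'-T_j\|\le\nu$, so $|\theta_k-\theta_k'|\le\nu$. The numbers $\theta_k'$ and $\theta_k''$ are the min-max values of $F_{j+1}[\cdot]/N_j[\cdot]$ and $F_{j+1}[\cdot]/N_{j+1}[\cdot]$. Since $0<N_{j+1}\le\tau^{-2}N_j$, we get $|\theta_k'|\le\tau^{-2}|\theta_k''|$. Thus
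\[
|\theta_k''|\le\tau\quad\Longrightarrow\quad|\theta_k'|\le\tau^{-1}\ \text{ and }\ |\theta_k|\le2\nu,
\]
which proves $m_{j+1}\le m_j$.

Suppose that equality holds. Then for each $k$, either $|\theta_k|\le2\nu$ and $|\theta_k'|\le\tau^{-1}$, or $|\theta_k|>\tau$ and $|\theta_k'|\ge\tau/2$. In both cases $|\theta_k'|\le\tau^{-1}+2(\theta_k')^2/\tau$. If $v$ is resonant, then $\psi=N_j^{1/2}v$ is a unit eigenvector of $T_j$ whose eigenvalue is of the first kind. So $\|T'\psi\|\le3\nu$, and
\[
|F_{j+1}[v]|=|\langle\psi,T'\psi\rangle|\le\tau^{-1}+2\|T'\psi\|^2/\tau\le19\nu^{-3}.\qedhere
\]
\end{proof}

The next claim is the only place where we need a lower bound on the decay of solutions. Its proof is the cone property (compare \cite{Imbrie,LZ,LSZ}).

\begin{cla}\label{cla:cone}
On $\mathcal A_j$, if $v$ is resonant at step $j$, then $1/2\le\|f\|^2\le1$.
\end{cla}
\begin{proof}[Proof of the claim]
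The upper bound follows from $N_j[v]=1$. Let $u=\tG_jv$ and $g=(H_{S_j}-E)u$. Then $g=v-t\one_Du=tF_jv$, so
\[
\|g\|\le2\tau\|N_jv\|\le2\tau\|N_j\|^{1/2}\le4\tau\nu .
\]
Consider a component of $S_j$. By (G1) and reflection, we may assume that its face with the largest first coordinate lies in $\partial_j$. Let $h_k$ be the maximum of $|u|$ over the $k$ hyperplanes of this component nearest to that face. Then $h_1\le1$. For $x$ in the next hyperplane, solve the equation at $x+e_1$ for $u(x)$. By \eqref{eq:M}, this gives $h_{k+1}\le(M-1)h_k+\|g\|$. Hence $\|u\|_\infty\le M^{W-1}(1+4\tau\nu)$, and
\[
\|v\|=\|(H_{S_j}+t\one_D-E)u\|\le ML^{d/2}\|u\|_\infty\le M^W\tau^2 .
\]
Therefore $1-\|f\|^2=\varepsilon_j\|v\|^2\le\tau^{-2j}\le1/2$.
\end{proof}

\begin{cla}\label{cla:drop}
Let $q=\frac12\rho(3\ell)^{-d}$ and $1\le j<J$. On $\mathcal A_j\cap\{m_j>0\}$,
\[
\Prob\big[\mathcal A_{j+1}\cap\{m_{j+1}=m_j\}\ \big|\ V|_{S_j}\big]\le1-q .
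\]
\end{cla}
\begin{proof}[Proof of the claim]
Condition on $V|_{S_j}$; all probabilities in this proof are conditional. Fix a resonant $v$ and the associated $f$. By Claim \ref{cla:cone}, we can fix $x\in\partial_j$ with $|f(x^+)|\ge1/\kappa$. Put
\[
Y=\{y\in S_{j+1}\setminus S_j:\ |y-x|\le\ell\},\qquad
\mathcal B=\mathcal A_{j+1}\cap\{m_{j+1}=m_j\}.
\]
Note that $v$, $f$ and $Y$ are now deterministic, and that $|Y|\le(3\ell)^d$.

On $\mathcal B$, let $w=\tG_{j+1}f$ and $h=\max_Y|w|$, so that $\|w\|\le\nu$. We show that $h\ge\kappa^{-3}$. The function $(H_{S_j}-E)(w|_{S_j})$ equals $w(z^+)$ at $z\in\partial_j$ and vanishes outside $\partial_j\cup D$. The cube $Q(x)\subset S_j$ avoids $D$ and is good, and $z^+\in Y$ for every $z\in Q(x)\cap\partial_j$. So Lemma \ref{lem:GRI} gives
\[
|w(x)|\le\kappa\ell^{d/2}h+\kappa^{-43}.
\]
The site $x^+$ and all its neighbours in $\Lambda$ other than $x$ belong to $Y$. Hence the equation for $w$ at $x^+$ gives $\kappa^{-1}\le Mh+|w(x)|$. Together these two inequalities imply $h\ge\kappa^{-3}$.

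Consequently there is a deterministic $y\in Y$ for which the event $\mathcal B_y=\mathcal B\cap\{|w(y)|\ge\kappa^{-3}\}$ satisfies $\Prob[\mathcal B_y]\ge(3\ell)^{-d}\Prob[\mathcal B]$. Obtain $V'$ from $V$ by resampling $V(y)$ independently, and put $\xi=V'(y)-V(y)$. Suppose that $V\in\mathcal B_y$, $|\xi|\ge1/M$ and $V'\in\mathcal B$. By \eqref{eq:update} and the rank-one resolvent formula, passing from $V$ to $V'$ changes $F_{j+1}[v]$ by an amount of modulus
\[
\frac{w(y)^2}{|\xi^{-1}+\tG_{j+1}(y,y)|}\ge\frac{\kappa^{-6}}{M+\nu}\ge\nu^{-2}>38\nu^{-3}.
\]
This contradicts Claim \ref{cla:count}, applied to both potentials. So $V\in\mathcal B_y$ and $|\xi|\ge1/M$ force $V'\notin\mathcal B$. Since $V'$ has the same law as $V$, \eqref{eq:M} gives
\[
1-\Prob[\mathcal B]\ge\rho\,\Prob[\mathcal B_y]\ge2q\,\Prob[\mathcal B].
\]
Thus $\Prob[\mathcal B]\le(1+2q)^{-1}\le1-q$.
\end{proof}

We can now finish the proof. Let $Z_j=2^{m_j}$ on $\mathcal A_j\cap\{m_j>0\}$, and $Z_j=0$ elsewhere. Claims \ref{cla:count} and \ref{cla:drop} give $\mathbb EZ_{j+1}\le(1-q/2)\,\mathbb EZ_j$. Since $m_1\le|D|\le K(3\ell)^d$,
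\begin{equation}\label{eq:survive}
\Prob[\mathcal A_J\cap\{m_J>0\}]\le2^{K(3\ell)^d}e^{-q(J-1)/2}.
\end{equation}

Suppose that $\mathcal G_D(E)$ and $\mathcal T_t$ hold, so that $\mathcal A_J$ holds, and that $m_J=0$. By \eqref{eq:update} with $S=\Lambda$, all eigenvalues of $N_J^{-1/2}F_\Lambda N_J^{-1/2}$ have modulus at least $\tau-\nu\ge1$. Hence $\|F_\Lambda^{-1}\|\le1/\varepsilon_J$. Let $P$ denote restriction to $D$. Multiplying out shows that $H_\Lambda-E$ has the inverse
\[
G_\Lambda(E)=\tG_\Lambda+\tG_\Lambda P^\top F_\Lambda^{-1}P\tG_\Lambda .
\]
Therefore $\|G_\Lambda(E)\|\le\nu+\nu^2M^{2W}\tau^{2J+4}\le\kappa^{3W}\le\mathcal N$.

It follows that, for each $t$, the probability of $\mathcal G_D(E)\cap\mathcal T_t\cap\{\|G_\Lambda(E)\|>\mathcal N\}$ is at most the right side of \eqref{eq:survive}. Integrate over $t\in[1,2]$, use Claim \ref{cla:shift}, and sum over $D$. This gives
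\[
\Prob\big[\mathcal G(E)\cap\{\|G_\Lambda(E)\|>\mathcal N\}\big]\le2L^{dK}2^{K(3\ell)^d}e^{-q(J-1)/2}\le e^{-K}.
\]
The last inequality holds because $qJ$ is of order $\rho\ell^{d+3}$, while the other exponents are $O(\ell^{d+2})$. Lemma \ref{lem:defects} completes the proof.
\end{proof}

\section{Larger scales}\label{sec:larger}
The rest of the argument follows the multi-scale analysis of \cite{FS,vDK,GK}. We give the details because we allow a growing number of bad cubes and need constants that do not depend on $M$.

\begin{lemma}[Gluing lemma]\label{lem:glue}
In the setting of Section \ref{sec:wegner}, suppose that $\mathcal G(E)$ holds, $|E'-E|\le e^{-2\gamma\ell}$ and $\|G_\Lambda(E')\|\le2\mathcal N$. Then $\Lambda$ is $(\gamma',E')$-good, where $\gamma'=\gamma(1-20\ell^{-1/2})$.
\end{lemma}
\begin{proof}
Choose $D$ such that $\mathcal G_D(E)$ holds. For a good $\ell$-cube $Q$ we have $\|G_Q(E')-G_Q(E)\|\le2\kappa^2e^{-2\gamma\ell}\le e^{-\gamma\ell}$. So the entries of $G_Q(E')$ obey twice the bound that defines goodness.

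Fix $y\in\Lambda$ and put $u=G_\Lambda(E')\one_y$. Let $x\in\Lambda\setminus D$ with $|x-y|\ge\ell$. By \eqref{eq:GRI} at energy $E'$, there is $z\in\Lambda$ with $\ell/4\le|z-x|\le\ell$ and
\begin{equation}\label{eq:step}
|u(x)|\le4d\ell^{d-1}e^{\gamma(\sqrt\ell+1-|z-x|)}|u(z)|\le e^{-\gamma''|z-x|}|u(z)|,
\end{equation}
where $\gamma''=\gamma(1-12\ell^{-1/2})$.

Put $b=\ell^{2d+9}$ and $h_k=\max\{|u(x)|:|x-y|\ge kb\}$, with $\max\emptyset=0$. The sequence $h_k$ is nonincreasing, and $h_0\le2\mathcal N$. Call $k\ge1$ \emph{clear} if $D$ has no site $x$ with $kb\le|x-y|\le(k+2)b$. At most $3K$ values of $k$ are not clear.

Let $k$ be clear, and let $|x-y|\in\{(k+1)b-1,(k+1)b\}$. Starting from $x$, we can iterate \eqref{eq:step} until the total length of the steps reaches $b-2\ell$. This gives $|u(x)|\le e^{-\gamma''(b-2\ell)}h_k$. Let $\chi$ be the indicator of $\{x:|x-y|\ge(k+1)b\}$. The function $(H_\Lambda-E')(\chi u)$ is supported on the two shells just considered, and is bounded by $2d$ times the maximum of $|u|$ there. Therefore
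\[
h_{k+1}\le\|\chi u\|\le4dL^{d/2}\mathcal Ne^{-\gamma''(b-2\ell)}h_k\le e^{-\gamma'b}h_k,
\]
where we used $\log(4dL^{d/2}\mathcal N)+2\gamma\ell\le2\gamma b/\ell$. It follows that for all $x\in\Lambda$,
\[
|u(x)|\le2\mathcal N\exp\big(-\gamma'(|x-y|-(3K+2)b)\big).
\]
Finally, $\log(2\mathcal N)+\gamma'(3K+2)b\le\gamma'\ell^{2d+12}\le\gamma'\sqrt L$.
\end{proof}

\begin{prop}[Multi-scale analysis]\label{prop:msa}
Assume the hypotheses of Theorem \ref{thm:criterion}. Let $I'\subset I$ be a compact interval and let $\zeta=\alpha^{-2}$. For each large $L$ there is $\gamma(L)\in[\gamma/2,\gamma]$ such that, for any two disjoint $L$-cubes $\Lambda$ and $\Lambda'$,
\[
\Prob\big[\text{for every $E\in I'$, $\Lambda$ or $\Lambda'$ is $(\gamma(L),E)$-good}\big]\ge1-e^{-L^\zeta}.
\]
\end{prop}
\begin{proof}
Put $\ell_0=\ell$, $\gamma_0=\gamma$, $\ell_{k+1}=\ell_k^\alpha$ and $\gamma_{k+1}=\gamma_k(1-20\ell_k^{-1/2})$. If $\ell_*$ is large, then $\gamma_k\ge\gamma/2$ for all $k$. By induction, every pair $(\ell_k,\gamma_k)$ satisfies \eqref{eq:hyp}. The first inequality persists because $\gamma_{k+1}\sqrt{\ell_{k+1}}\ge\alpha\gamma_k\sqrt{\ell_k}$. The second persists by Proposition \ref{prop:wegner} and Lemma \ref{lem:glue}, because $2e^{-\ell_k^2}\le\ell_{k+1}^{-A}$.

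Given a large $L$, choose $k$ with $\ell_{k+1}\le L<\ell_{k+2}$, and put $\gamma(L)=\gamma_{k+1}$. We use the notation of Section \ref{sec:wegner} for the pair $(\ell_k,\gamma_k)$. Choose an $e^{-2\gamma\ell_k}$-dense subset of $I$ with at most $Ce^{2\gamma\ell_k}$ points. By Lemma \ref{lem:defects}, outside an event of probability at most $2Ce^{2\gamma\ell_k-\ell_k^2}$, the event $\mathcal G(E)$ holds for both cubes at each of these points.

Next condition on $V|_{\Lambda'}$, and apply Proposition \ref{prop:wegner} to $\Lambda$ at each eigenvalue of $H_{\Lambda'}$ in $I$. Outside an event of probability at most $2L^de^{-\ell_k^2}$, all these eigenvalues are at distance at least $1/\mathcal N$ from $\sigma(H_\Lambda)$. For large $L$, the $1/\mathcal N$-neighbourhood of $I'$ lies in $I$. So for every $E\in I'$, one of $\|G_\Lambda(E)\|$ and $\|G_{\Lambda'}(E)\|$ is at most $2\mathcal N$, and Lemma \ref{lem:glue} shows that the corresponding cube is good. Since $\ell_k\ge L^\zeta$, the two exceptional probabilities add up to at most $e^{-L^\zeta}$ for large $L$.
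\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Choose a compact interval $I'\subset I$ whose interior contains the given compact set. Let $\Lambda_r(x)$ be the cube with centre $x$ and side $L=2r+1$. Suppose that $r$ is large, that $\Lambda_r(x)$ is $(\gamma(L),E)$-good, and that $Hu=Eu$ on $\Lambda_r(x)$. Then the identity \eqref{eq:GRI} gives
\begin{equation}\label{eq:centre}
|u(x)|\le e^{-\gamma r/3}\max_{|z-x|=r+1}|u(z)| .
\end{equation}

By the Borel--Cantelli lemma, the following holds almost surely. For every $x_0$ and all large $r$, the event of Proposition \ref{prop:msa} occurs for all pairs $\Lambda_r(x_0),\Lambda_r(x)$ with $|x-x_0|\in\{2r+1,2r+2\}$. Let $u$ be a polynomially bounded solution with energy $E\in I'$, and choose $x_0$ with $u(x_0)\ne0$. By \eqref{eq:centre}, $\Lambda_r(x_0)$ is bad for all large $r$. So each of the cubes $\Lambda_r(x)$ is good, and \eqref{eq:centre} shows that $u$ decays exponentially.

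For the dynamical bound, let $|x-y|\in\{2r+1,2r+2\}$ with $r$ large, and suppose that the event of Proposition \ref{prop:msa} occurs for $\Lambda_r(x)$ and $\Lambda_r(y)$. Let $\Omega$ be a cube containing $\Lambda_{r+1}(x)\cup\Lambda_{r+1}(y)$, and let $\{\psi\}$ be an orthonormal eigenbasis of $H_\Omega$. Each $\psi$ with eigenvalue in $I'$ satisfies \eqref{eq:centre} at $x$ or at $y$. By the Cauchy--Schwarz inequality, $\sum_\psi|\psi(z)\psi(z')|\le1$ for all $z,z'$. Hence
\[
\sum_{\psi\text{ with eigenvalue in }I'}|\psi(x)\psi(y)|\le Cr^{d-1}e^{-\gamma r/3}.
\]
This bounds the total variation on $I'$ of the spectral measure of $H_\Omega$ associated with $\one_x$ and $\one_y$. As $\Omega\uparrow\Z^d$, these measures converge weakly to the corresponding measure for $H$. So the same bound holds for $H$ on the interior of $I'$. On the complementary event, the total variation is at most $1$. Taking expectations gives the second property of Definition \ref{def:loc}.
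\end{proof}

\end{document}
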